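\documentclass{amsart}
\usepackage{amssymb,amscd,amsthm,amsmath}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bfe}{\mathbf{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\defi}[1]{\textsf{#1}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}

\title[An elementary construction of Ulrich bundles]{An elementary construction of Ulrich bundles for large multiples of any polarization}
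\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of the theorem of Coskun and Nuer that an integral Cohen--Macaulay projective variety $X$ with an ample divisor $H$ carries an Ulrich bundle for $mH$ for all sufficiently large $m$. The bundle comes from the kernel of a general map between sums of line bundles on the fiber product $X\times_{\PP^n}(\PP^1)^n$. Its cohomology is controlled by a count of initial monomials and a dimension count. The proof uses no representation theory, uniform position theorem or noncommutative rank, and it is valid in every characteristic. As a consequence, a smooth projective variety over an algebraically closed field of positive characteristic carries an Ulrich bundle for every polarization.
\end{abstract}

\maketitle

\section{Introduction}

The existence problem for Ulrich sheaves was posed by Eisenbud and Schreyer \cite[p.~543]{ES03}. Over $\mathbb C$, Anghel \cite{Anghel} and Lopez \cite{Lopez} found smooth polarized varieties without Ulrich bundles, and Coskun and Nuer \cite{CN} then showed that such bundles appear once the polarization is replaced by a large multiple. The purpose of this paper is to give an elementary proof of the latter result. We work over an algebraically closed field $k$ of arbitrary characteristic.

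\begin{definition}
Let $H$ be an ample Cartier divisor on a projective variety $X$ of dimension $n$. A coherent sheaf $E$ of dimension $n$ is \defi{Ulrich} for $H$ if all cohomology groups of $E(-H),\dots,E(-nH)$ vanish. If $E$ is also locally free, it is an \defi{Ulrich bundle}.
\end{definition}

For very ample $H$, an Ulrich sheaf expresses a power of the Chow form of $X$ as a determinant \cite{ES03} and identifies the cone of cohomology tables of $X$ with that of $\PP^n$ \cite{ES11}. See \cite{Beauville} for an introduction and many examples. We prove the following statement, which for $k=\mathbb C$ is the main theorem of Coskun and Nuer \cite[Theorem~1.2]{CN}.

\begin{theorem}\label{thm-main}
Let $H$ be an ample Cartier divisor on an integral Cohen--Macaulay projective variety $X$ over $k$. There is an integer $m_0$ such that $X$ carries an Ulrich bundle for $mH$ for every integer $m\ge m_0$.
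\end{theorem}

The case of smooth surfaces is due to Coskun and Huizenga over $\mathbb C$ \cite[Theorem~4.3]{CH} and to Pine in positive characteristic \cite{Pine}. In higher dimension, the only earlier proof we know is that of \cite{CN}. It uses the uniform position theorem to build a cyclic cover whose Artinian reduction satisfies a slope inequality. It then solves for a sum of homogeneous bundles with a prescribed Hilbert polynomial, studies their cohomology using Borel--Bott--Weil, Pieri's rule and complete reducibility, and finishes with noncommutative rank and a degeneration. None of these steps is needed here. Beyond basic facts on finite morphisms and coherent cohomology, the only result we quote is Horrocks' splitting criterion.

The proof in \cite{CN} requires characteristic zero, and the case of positive characteristic is raised as a question in \cite[Remark~1.15]{CN}. Pine observed that in characteristic $p$ the Frobenius morphism turns an asymptotic existence theorem into one for the given polarization. Theorem~\ref{thm-main} therefore extends his theorem on surfaces \cite[Theorem~1.1]{Pine} to all dimensions.

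\begin{corollary}\label{cor-charp}
Let $X$ and $H$ be as in Theorem~\ref{thm-main}, and suppose that $k$ has characteristic $p>0$. Then there is an Ulrich sheaf for $H$ with support $X$. If $X$ is smooth, there is an Ulrich bundle for $H$.
\end{corollary}

\begin{proof}
Take an Ulrich bundle $E$ for $p^rH$ with $r\gg0$, and let $F:X\to X$ be the $r$th power of the absolute Frobenius. Then $F$ is finite and surjective, and $F^*\OO_X(H)\cong\OO_X(p^rH)$. Hence $F_*E$ has support $X$ and
\[
H^j(X,(F_*E)(-iH))\cong H^j(X,E(-ip^rH))=0\qquad(1\le i\le n,\ j\ge0).
\]
When $X$ is smooth, $F$ is flat, so $F_*E$ is locally free.
\end{proof}

The construction also bounds the rank of the bundle in Theorem~\ref{thm-main} by a polynomial in $m$ (Remark~\ref{rem-rank}). We do not treat the results of \cite{CN} on representation type. Since the theorem is trivial for a point, we assume from now on that $n=\dim X\ge1$.

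\subsection*{The strategy of the proof}
We pull back a finite projection $X\to\PP^n$ along the quotient map $Z=(\PP^1)^n\to\PP^n$. This gives an irreducible scheme $Y$ which is finite and flat over both $X$ and $Z$ (\S\ref{sec-cover}). The Ulrich bundle is the pushforward to $X$ of the kernel of a general map
\[
\psi:A^{\oplus N}\longrightarrow B_1^{\oplus N_1}\oplus\dots\oplus B_n^{\oplus N_n},
\]
where $A,B_1,\dots,B_n$ are line bundles on $Y$. At the $i$th twist in the Ulrich condition, they all have cohomology only in degree $i-1$. We find the multiplicities by solving a nearly diagonal linear system, which says that the source and the target have cohomology of equal dimension at each twist (\S\ref{sec-kernel}).

A dimension count shows that $\psi$ induces isomorphisms on cohomology, provided that every proper nonzero subspace of the cohomology of $A$ generates a strictly larger fraction of the cohomology of each $B_h$. We prove this in \S\ref{sec-growth}. Let $e$ be the degree of $Y$ over $Z$. Each cohomology group has a basis of Laurent monomials indexed by $e$ almost identical boxes in $\ZZ^n$, and the initial monomials of a subspace fill some fraction of each box. Multiplication by monomials increases any fraction other than $0$ or $1$. To compare different boxes, we center the coordinates at the generic point of $Z$. The fiber of $Y$ there is a field, so an initial monomial can be moved from any box to any other. Our line bundles differ by degrees proportional to $m$. As a result, these gains outweigh the differences between the boxes, which have relative size $O(1/m)$.

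\begin{remark}
Several ingredients come from earlier work. From \cite{CN} we take the plan of constructing a kernel bundle on a finite flat cover, the reduction to a growth estimate for subspaces at each twist, and Lemma~\ref{lem-split}. Lemma~\ref{lem-count} and its proof are a special case of a theorem of Coskun, Huizenga and Smith \cite[Theorem~2.6]{CHS}. We include proofs of both lemmas. Eisenbud and Schreyer used line bundles on $(\PP^1)^n$ to construct supernatural bundles on $\PP^n$ \cite[\S6]{ES09}. The same line bundles yield the lim Ulrich sequences of Ma \cite{Ma} and Iyengar, Ma and Walker \cite[\S7]{IMW}, and the weakly Ulrich bundles of Pine \cite{Pine}. Estimating the growth of a subspace by its initial monomials is Macaulay's method, and the averaging in Lemma~\ref{lem-box} is the usual proof of the Efron--Stein inequality \cite{EfronStein} for an indicator function. The new ingredients are Proposition~\ref{prop-stable}, with its use of the generic fiber, and the choice of line bundles in \S\ref{sec-kernel}.
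\end{remark}

\section{Setup and preliminaries}\label{sec-prelim}
In this section, we choose the projection to $\PP^n$, describe the cohomology of line bundles on $(\PP^1)^n$, and give a criterion for a general block matrix to be invertible.

\subsection{The projection}
Since $X$ is Cohen--Macaulay, Serre vanishing and Serre duality \cite[III.5.3 and III.7.7]{Hartshorne} provide an integer $C\ge0$ such that
\[
H^j(X,\OO_X(dH))=0\qquad(0<j<n,\ |d|>C).
\]

\begin{notation}\label{not-phi}
Fix an integer $q>n(2C+1)$ such that $qH$ is very ample, and fix a smooth closed point $x\in X$. Embed $X$ by $qH$ and project from a linear space of codimension $n+1$ that meets neither $X$ nor its embedded tangent space at $x$. This gives a finite map $\phi:X\to\PP^n$ which is \'etale at $x$ and satisfies $\phi^*\OO_{\PP^n}(1)\cong\OO_X(qH)$. It is flat because $X$ is Cohen--Macaulay \cite[Tag 00R4]{Stacks}. Let $e$ be its degree.
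\end{notation}

Horrocks' criterion \cite{Horrocks} states that a vector bundle $G$ on $\PP^n$ is a direct sum of line bundles if $H^j(\PP^n,G(l))=0$ for all $0<j<n$ and all $l\in\ZZ$.

\begin{lemma}[cf.\ {\cite[\S2]{CN}}]\label{lem-split}
For every integer $m$ there is an integer $t$ such that
\[
\phi_*\OO_X((t-im)H)\cong\bigoplus_{u=1}^e\OO_{\PP^n}(d_{iu})\qquad(1\le i\le n),
\]
where $|d_{iu}+im/q|$ is bounded independently of $m$.
\end{lemma}

\begin{proof}
Call an integer $d$ good if it is not congruent modulo $q$ to an integer in $[-C,C]$. Since
\[
\phi_*\OO_X(dH)\otimes\OO_{\PP^n}(l)\cong\phi_*\OO_X((d+lq)H),
\]
Horrocks' criterion shows that $\phi_*\OO_X(dH)$ splits when $d$ is good. The same formula and the finiteness of the set of residues show that the degrees of the summands are $d/q+O(1)$. For each $i$, at most $2C+1$ values of $t\in\{0,\dots,q-1\}$ fail to make $t-im$ good. As $q>n(2C+1)$, some value works for all $i$.
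\end{proof}

\subsection{Monomial bases}\label{sec-monomials}
The following description is valid over any field. Let $Z=(\PP^1)^n$, with affine coordinates $z_1,\dots,z_n$. For $a\in\ZZ^n$, let $\OO_Z(a)$ be the line bundle of the divisor $\sum_j a_j\{z_j=\infty\}$, so that its global sections are polynomials in $z_1,\dots,z_n$. Write $\one=(1,\dots,1)$.

\begin{notation}
For an integer $a\ne-1$, set
\[
I(a)=\begin{cases}\{0,1,\dots,a\}&\text{if }a\ge0,\\ \{a+1,\dots,-1\}&\text{if }a\le-2.\end{cases}
\]
For $a\in\ZZ^n$ with no coordinate equal to $-1$, let $I(a)$ be the box $I(a_1)\times\dots\times I(a_n)$. The \defi{density} of a subset $S\subseteq I(a)$ is $|S|/|I(a)|$.
\end{notation}

By the \v Cech complex on $\PP^1$ and the K\"unneth formula, such an $\OO_Z(a)$ has cohomology in a single degree, equal to the number of negative coordinates of $a$. The Laurent monomials $z^\lambda$ with $\lambda\in I(a)$ form a basis of this group. Suppose that $b$ is another such vector, with its negative coordinates in the same positions as those of $a$. Then a section of $\OO_Z(b-a)$ maps the cohomology of $\OO_Z(a)$ to that of $\OO_Z(b)$ by multiplying Laurent polynomials and discarding the monomials whose exponents lie outside $I(b)$.

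\subsection{A dimension count}
Given a bilinear map $\cB\times U\to V$ of nonzero finite-dimensional $k$-vector spaces and a subspace $W\subseteq U$, write $\cB W$ for the span of the image of $\cB\times W$.

\begin{definition}
The map $\cB\times U\to V$ is \defi{stable} if $\cB U=V$ and
\[
\frac{\dim\cB W}{\dim V}>\frac{\dim W}{\dim U}\qquad\text{for every subspace }0\ne W\subsetneq U.
\]
\end{definition}

\begin{lemma}[cf.\ {\cite[Theorem~2.6]{CHS}}]\label{lem-count}
Let $\cB_h\times U\to V_h$ be stable for $1\le h\le n$. Let $N,N_1,\dots,N_n$ be positive integers with
\[
N\dim U=\sum_hN_h\dim V_h\qquad\text{and}\qquad\sum_hN_h\ge(\dim U)^3.
\]
Then a general element $\psi$ of $\cP=\bigoplus_h\operatorname{Mat}_{N_h\times N}(\cB_h)$ defines an isomorphism $U^{\oplus N}\to\bigoplus_hV_h^{\oplus N_h}$.
\end{lemma}

\begin{proof}
Put $d=\dim U$. For $1\le w\le d$, let $\Sigma_w\subset U^{\oplus N}$ be the locus of vectors whose $N$ entries span a subspace of dimension $w$. Then $\dim\Sigma_w\le w(d-w)+Nw$.

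Suppose that the entries of $v\in\Sigma_w$ span $W$. The linear map $\psi\mapsto\psi(v)$ has image $\bigoplus_h(\cB_hW)^{\oplus N_h}$, so its kernel has codimension $\sum_hN_h\dim\cB_hW$ in $\cP$. If $w=d$, this codimension is $Nd$. If $w<d$, stability gives $d\dim\cB_hW\ge w\dim V_h+1$, so the codimension is at least $Nw+\frac1d\sum_hN_h\ge Nw+d^2$. In both cases it is at least $\dim\Sigma_w$.

Hence $\{(v,\psi)\mid v\ne0,\ \psi(v)=0\}$ has dimension at most $\dim\cP$. Its nonempty fibers over $\cP$ have positive dimension, so it does not dominate $\cP$. A general $\psi$ is therefore injective, and its source and target have the same dimension.
\end{proof}

\section{Construction of the fiber product $Y$}\label{sec-cover}
In this section, we define the cover on which the rest of the proof takes place. We keep the notation of \S\ref{sec-prelim}.

Identify $\PP^n$ with the space of binary forms of degree $n$ in such a way that $\phi(x)$ is the $n$th power of a linear form. Multiplication of linear forms defines a finite flat map $\sigma:Z\to\PP^n$ of degree $n!$ with $\sigma^*\OO_{\PP^n}(1)\cong\OO_Z(\one)$. By unique factorization, exactly one point of $Z$ lies over $\phi(x)$.

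\begin{definition}
Let $Y=X\times_{\PP^n}Z$, with projections $f$ and $\pi$ as in the diagram
\[
\begin{CD}
Y @>{\pi}>> Z\\
@V{f}VV @VV{\sigma}V\\
X @>{\phi}>> \PP^n.
\end{CD}
\]
Set $D=f^*H$. For a sheaf $G$ on $Y$ and $a\in\ZZ^n$, write $G(a)=G\otimes\pi^*\OO_Z(a)$.
\end{definition}

The maps $f$ and $\pi$ are finite and flat, of degrees $n!$ and $e$. Since $\phi$ is affine, $\pi_*f^*\cong\sigma^*\phi_*$. In the notation of Lemma~\ref{lem-split}, this gives
\begin{equation}\label{eq-split}
\pi_*\OO_Y((t-im)D)\cong\bigoplus_{u=1}^e\OO_Z(d_{iu}\one)\qquad(1\le i\le n).
\end{equation}

\begin{lemma}\label{lem-field}
The generic fiber of $\pi$ is the spectrum of a field.
\end{lemma}

\begin{proof}
Since $f$ is finite flat and $X$ is irreducible, every irreducible component of $Y$ maps onto $X$. Each component therefore contains the unique point $y$ over $x$. As $\phi$ is \'etale at $x$, the map $\pi$ is \'etale at $y$, so $y$ is a smooth point of $Y$. Hence $Y$ is irreducible and generically reduced, which proves the lemma.
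\end{proof}

\section{Growth of subspaces under multiplication}\label{sec-growth}
In this section, we show that multiplication maps on $Y$ are stable when all the degrees involved are large and comparable. We begin with the corresponding statement for sets of monomials. Sums and differences of sets are taken elementwise.

\begin{lemma}\label{lem-box}
Let $a,b\in\ZZ^n$ and $c\ge0$. Suppose that for each $j$ we have either $0\le a_j\le b_j$ or $a_j\le b_j\le-2$, and that
\[
b_j-a_j\ge nc\max\bigl(|I(a_j)|,|I(b_j)|\bigr).
\]
If $S\subseteq I(a)$ has density $\theta$, then the set $S[b]:=(S+I(b-a))\cap I(b)$ has density at least $\theta+c\theta(1-\theta)$ in $I(b)$.
\end{lemma}

\begin{proof}
First let $n=1$. Put $\delta=b-a$, $l=|I(a)|$ and $l'=|I(b)|$, and let $\theta'$ be the density of $S[b]$. Since $\delta=|l'-l|$, we have $c\le1$. We may thus assume that $S\ne\emptyset$ and $S[b]\ne I(b)$. Note that $|T\pm I(\delta)|\ge|T|+\delta$ for every nonempty finite set $T\subset\ZZ$.

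If $a\ge0$, then $l'=l+\delta$ and $S[b]=S+I(\delta)$. Hence
\[
\theta'\ge\frac{\theta l+\delta}{l'}=\theta+\frac{\delta}{l'}(1-\theta)\ge\theta+c(1-\theta).
\]
If $b\le-2$, then $l'=l-\delta$. For $T=I(b)\setminus S[b]$, the set $T-I(\delta)$ lies in $I(a)\setminus S$. Thus $|T|+\delta\le l-|S|$, that is, $|S[b]|\ge|S|$. Hence
\[
\theta'\ge\frac{\theta l}{l'}=\theta+\frac{\delta}{l'}\theta\ge\theta+c\theta.
\]
This proves the lemma for $n=1$.

For general $n$, partition $I(a)$ into lines $\ell$ parallel to the $j$th axis. Let $\theta_\ell=|S\cap\ell|/|\ell|$, and let $v_j$ be the average of $\theta_\ell(1-\theta_\ell)$ over these lines. Choose two points of $I(a)$ uniformly and independently, and walk from the first to the second by changing the coordinates one at a time, in order. The endpoints of the $j$th step are independent uniform points on a uniformly chosen line in direction $j$. This step therefore goes from $S$ to its complement with probability $v_j$. The whole walk starts in $S$ and ends outside $S$ with probability $\theta(1-\theta)$. Hence $\sum_jv_j\ge\theta(1-\theta)$, and we can fix $j$ with $nv_j\ge\theta(1-\theta)$.

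Now pass from $a$ to $b$ one coordinate at a time, starting with the $j$th. At each step, replace the current set $T$ by $T[a']$, where $a'$ is the new vector. The final set is contained in $S[b]$. Each step acts separately on the lines in one direction, so the case $n=1$ applies to each line with the constant $nc$. The first step raises the density by at least $ncv_j\ge c\theta(1-\theta)$, and the other steps do not lower it.
\end{proof}

We now come to the main estimate.

\begin{proposition}\label{prop-stable}
Fix a constant $C_0$ and vectors $\alpha,\beta\in\RR^n$ with $\alpha_j<\beta_j$ and $\alpha_j\beta_j>0$ for all $j$. Let $\kappa$ be the number of negative coordinates of $\alpha$. The following holds for every sufficiently large real number $M$. Let $L$ be a line bundle on $Y$ and let $\delta,a_1,\dots,a_e\in\ZZ^n$ be vectors such that
\[
\pi_*L\cong\bigoplus_{u=1}^e\OO_Z(a_u),\qquad\|a_u-M\alpha\|\le C_0,\qquad\|a_u+\delta-M\beta\|\le C_0.
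\]
\begin{enumerate}
\item The only nonzero cohomology groups of $L$ and $L(\delta)$ are $U=H^\kappa(Y,L)$ and $V=H^\kappa(Y,L(\delta))$, and
\[
\dim U=eM^n\prod_j|\alpha_j|+O(M^{n-1}),\qquad\dim V=eM^n\prod_j|\beta_j|+O(M^{n-1}).
\]
\item For $\cB=H^0(Y,\OO_Y(\delta))$, the multiplication map $\cB\times U\to V$ is stable.
\end{enumerate}
Here and in the proof, implied constants depend only on $\pi$, $\alpha$, $\beta$ and $C_0$.
\end{proposition}

\begin{proof}
Since $\pi$ is finite, (1) follows from \S\ref{sec-monomials}. To prove (2), fix a subspace $W\subseteq U$.

{\bf Step 1.} We center the coordinates at the generic point. Extend scalars from $k$ to the function field $K=k(Z)$. This does not change the dimensions of $U$, $V$, $W$ or $\cB W$, and we keep the same names for these spaces. The generic point of $Z$ defines a $K$-point $o$ of $Z_K$. After translating the coordinates $z_j$, we may assume that $o$ is the origin. By Lemma~\ref{lem-field}, the fiber of $Y_K$ over $o$ is $\Spec K'$ for a field $K'$. Since $\OO_Y(\one)$ is ample, there is an integer $s\ge0$, depending only on $\pi$, for which restriction to this fiber
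\[
R:=H^0(Y_K,\OO_{Y_K}(s\one))\longrightarrow K'
\]
is surjective.

Through the splitting of $\pi_*L$, a section $r\in R$ acts by an $e\times e$ matrix $r(z)$ of polynomials. Its constant term $r(0)$ is the action of the image of $r$ in $K'$ on the fiber $K^e$ of $\pi_*L$ at $o$. This fiber is one-dimensional over $K'$ because $L$ is a line bundle. Consequently,
\begin{equation}\label{eq-transitive}
\{r(0)w_0\mid r\in R\}=K^e\qquad\text{for every nonzero }w_0\in K^e.
\end{equation}

{\bf Step 2.} We pass to initial monomials. Let $\bfe_1,\dots,\bfe_e$ be the standard basis of $K^e$. By \S\ref{sec-monomials}, the monomials $z^\lambda\bfe_u$ with $\lambda\in I(a_u)$ form a basis of $U$, and those with $\lambda\in I(a_u+\delta)$ form a basis of $V$. Order monomials lexicographically by $\lambda$, breaking ties by $u$. The initial monomial of a nonzero vector is the smallest one that occurs in it. Set
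\begin{align*}
S_u&=\{\lambda\in I(a_u)\mid z^\lambda\bfe_u\text{ is the initial monomial of a vector in }W\},\\
S'_u&=\{\lambda\in I(a_u+\delta)\mid z^\lambda\bfe_u\text{ is the initial monomial of a vector in }\cB W\}.
\end{align*}
By Gaussian elimination, $\dim W=\sum_u|S_u|$ and $\dim\cB W=\sum_u|S'_u|$. Let $\theta_u$ and $\theta'_u$ be the densities of $S_u$ and $S'_u$. We claim that there is a constant $0<c\le\frac12$, depending only on $\alpha$ and $\beta$, such that for large $M$
\begin{align}
\theta'_u&\ge\theta_u+c\theta_u(1-\theta_u)&&\text{for all }u,\label{eq-same}\\
\theta'_v&\ge\theta_u-O(1/M)&&\text{for all }u,v.\label{eq-different}
\end{align}

Let $w\in W$ have initial monomial $z^\lambda\bfe_u$. If $\mu\in I(\delta)$ and $\lambda+\mu\in I(a_u+\delta)$, then $z^\mu w\in\cB W$ has initial monomial $z^{\lambda+\mu}\bfe_u$. Thus $S'_u\supseteq S_u[a_u+\delta]$. Since $\delta=M(\beta-\alpha)+O(1)$ and the boxes have sides of length $O(M)$, Lemma~\ref{lem-box} gives \eqref{eq-same}.

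Next, write $w$ as $z^\lambda w_0$ plus terms with larger exponents, where $0\ne w_0\in K^e$. Given $v$, use \eqref{eq-transitive} to choose $r\in R$ with $r(0)w_0=\bfe_v$. The nonconstant terms of $r(z)$ strictly increase exponents in the lexicographic order. Hence, if $\mu\in I(\delta-s\one)$ and $\lambda+\mu\in I(a_v+\delta)$, then $z^\mu rw\in\cB W$ has initial monomial $z^{\lambda+\mu}\bfe_v$. This shows that
\[
S'_v\supseteq S_u[a_u+\delta-s\one]\cap I(a_v+\delta).
\]
By Lemma~\ref{lem-box}, the set $S_u[a_u+\delta-s\one]$ has density at least $\theta_u$ in $I(a_u+\delta-s\one)$. This box and $I(a_v+\delta)$ both have $M^n\prod_j|\beta_j|+O(M^{n-1})$ elements, and their symmetric difference has $O(M^{n-1})$ elements. This gives \eqref{eq-different}.

If $W=U$, then \eqref{eq-same} shows that $\cB W=V$. From now on, assume that $0\ne W\ne U$.

{\bf Step 3.} We bound the spread of the densities by the largest gain. Let $\theta_+$ and $\theta_-$ be the largest and the smallest of the $\theta_u$, and let $\gamma=\max_u(\theta'_u-\theta_u)$. We claim that for large $M$
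\begin{equation}\label{eq-gain}
\gamma\ge\frac c3(\theta_+-\theta_-).
\end{equation}
If $\theta_+\le\frac23$, then $\gamma\ge\frac c3\theta_+$ by \eqref{eq-same}. If $\theta_-\ge\frac13$, then $\gamma\ge\frac c3(1-\theta_-)$ by \eqref{eq-same}. In the remaining case $\theta_+-\theta_->\frac13$, and \eqref{eq-different} gives $\gamma\ge\frac13-O(1/M)\ge\frac c3$. Each of these bounds implies \eqref{eq-gain}.

Moreover, $\gamma>0$. Otherwise the $\theta_u$ would all be equal by \eqref{eq-gain}, and their common value would be $0$ or $1$ by \eqref{eq-same}. This would mean that $W=0$ or $W=U$.

{\bf Step 4.} We sum over the boxes. The weights $p_u=|I(a_u)|/\dim U$ and $p'_u=|I(a_u+\delta)|/\dim V$ are both $1/e+O(1/M)$, and $\sum_up_u=\sum_up'_u=1$. Therefore
\begin{align*}
\frac{\dim\cB W}{\dim V}-\frac{\dim W}{\dim U}
&=\sum_up'_u\theta'_u-\sum_up_u\theta_u\\
&=\sum_up'_u(\theta'_u-\theta_u)+\sum_u(p'_u-p_u)(\theta_u-\theta_-).
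\end{align*}
In the last line, the terms of the first sum are nonnegative by \eqref{eq-same}, so this sum is at least $\gamma/(2e)$ for large $M$. The second sum is $O(\gamma/M)$ by \eqref{eq-gain}. The total is thus positive once $M$ exceeds a bound that does not depend on $L$, $\delta$ or $W$.
\end{proof}

\section{Constructing the kernel bundle}\label{sec-kernel}
In this section, we choose the line bundles and their multiplicities, and we prove Theorem~\ref{thm-main}. We first solve the numerical problem in the limit $m\to\infty$.

\begin{notation}
For $y\in\RR^n$ and $1\le i\le n$, set $P_i(y)=\prod_{j=1}^n|y_j-i|$.
\end{notation}

\begin{lemma}\label{lem-numerics}
There are vectors $\alpha,\beta^{(1)},\dots,\beta^{(n)}\in\RR^n$ with $j<\alpha_j<\beta^{(h)}_j<j+1$ for all $j$ and $h$, such that the matrix $\bigl(P_i(\beta^{(h)})\bigr)_{i,h}$ is invertible and the solution of
\[
P_i(\alpha)=\sum_{h=1}^n\nu_hP_i(\beta^{(h)})\qquad(1\le i\le n)
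\]
satisfies $\nu_h>0$ for all $h$ and $\sum_h\nu_h<1$.
\end{lemma}

\begin{proof}
For small $\epsilon>0$, take $\alpha_j=j+\epsilon$, $\beta^{(h)}_h=h+\frac12$, and $\beta^{(h)}_j=j+2\epsilon$ for $j\ne h$. As $\epsilon\to0$, the ratio $P_i(\alpha)/\epsilon$ tends to $(i-1)!\,(n-i)!$, and the matrix tends to the diagonal matrix with entries $\frac12(i-1)!\,(n-i)!$. Hence $\nu_h/\epsilon\to2$ for every $h$, and any sufficiently small $\epsilon$ works.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
Fix vectors as in Lemma~\ref{lem-numerics}. Let $m$ be a large integer, put $M=m/q$, and choose $t$ as in Lemma~\ref{lem-split}. Rounding each coordinate down, define line bundles on $Y$ by
\[
A=\OO_Y(tD)\bigl(\lfloor M\alpha\rfloor\bigr),\qquad B_h=\OO_Y(tD)\bigl(\lfloor M\beta^{(h)}\rfloor\bigr)\qquad(1\le h\le n).
\]
Then $B_h=A(\delta_h)$, where $\delta_h=\lfloor M\beta^{(h)}\rfloor-\lfloor M\alpha\rfloor$ has nonnegative coordinates.

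{\bf Step 1.} We compute the cohomology at each twist. Let $1\le i\le n$. By \eqref{eq-split}, the bundle $\pi_*(A(-imD))$ is a sum of line bundles of multidegree $M(\alpha-i\one)+O(1)$. Adding $\delta_h$ to these multidegrees gives $M(\beta^{(h)}-i\one)+O(1)$. In both $\alpha-i\one$ and $\beta^{(h)}-i\one$, the first $i-1$ coordinates are negative and the rest are positive. We may therefore apply Proposition~\ref{prop-stable} to each of these $n^2$ pairs of vectors. For all large $m$, the only nonzero cohomology groups of $A(-imD)$ and $B_h(-imD)$ are
\[
U_i=H^{i-1}(Y,A(-imD))\quad\text{and}\quad V_{ih}=H^{i-1}(Y,B_h(-imD)),
\]
and each map $\Hom(A,B_h)\times U_i\to V_{ih}$ is stable. Furthermore, as $m\to\infty$,
\[
\frac{\dim U_i}{eM^n}\longrightarrow P_i(\alpha),\qquad\frac{\dim V_{ih}}{eM^n}\longrightarrow P_i(\beta^{(h)}).
\]

{\bf Step 2.} We choose the multiplicities. By Lemma~\ref{lem-numerics} and continuity, for all large $m$ the system
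\begin{equation}\label{eq-system}
\dim U_i=\sum_{h=1}^n\nu_h(m)\dim V_{ih}\qquad(1\le i\le n)
\end{equation}
has a unique solution, and this solution satisfies $\nu_h(m)>0$ and $\sum_h\nu_h(m)<1$. It is rational because the coefficients are integers. Fix such an $m$. Choose a large and divisible integer $N$ so that the numbers $N_h=N\nu_h(m)$ are integers and
\begin{equation}\label{eq-N}
\sum_hN_h\ge\max_i(\dim U_i)^3,\qquad N-\sum_hN_h\ge n.
\end{equation}

{\bf Step 3.} We take the kernel of a general map
\[
\psi:A^{\oplus N}\longrightarrow\bigoplus_{h=1}^nB_h^{\oplus N_h}.
\]
For each $i$, Lemma~\ref{lem-count} shows that the induced map $U_i^{\oplus N}\to\bigoplus_hV_{ih}^{\oplus N_h}$ is an isomorphism for $\psi$ in a nonempty open subset of the vector space of all such maps.

The surjective maps $\psi$ also form an open subset, since $Y$ is projective. To see that it is nonempty, consider maps $\OO_Z^{\oplus N}\to\bigoplus_h\OO_Z(\delta_h)^{\oplus N_h}$. The target is globally generated, so the maps that fail to be surjective at a given point of $Z$ have codimension $N-\sum_hN_h+1>\dim Z$. A general one is thus surjective everywhere, and we may pull it back to $Y$ and tensor it with $A$.

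Choose $\psi$ in the intersection of these $n+1$ open sets. Then $E=\ker\psi$ is a vector bundle of positive rank on $Y$. By the long exact sequence, $E(-imD)$ has no cohomology for $1\le i\le n$. Since $f$ is finite flat, $f_*E$ is a vector bundle of positive rank on $X$, and
\[
H^j(X,(f_*E)(-imH))\cong H^j(Y,E(-imD))=0\qquad(1\le i\le n,\ j\ge0).
\]
Hence $f_*E$ is an Ulrich bundle for $mH$.
\end{proof}

\begin{remark}\label{rem-rank}
Coskun and Nuer ask for bounds on the rank \cite[Problem~1.11]{CN}. By Cramer's rule applied to \eqref{eq-system}, we may take $N$ to be any multiple of $|\det(\dim V_{ih})|=O(m^{n^2})$ that satisfies \eqref{eq-N}. We have $\dim U_i=O(m^n)$, and $\sum_h\nu_h(m)$ tends to a limit strictly between $0$ and $1$. So we can choose $N=O(m^{n^2}+m^{3n})$. The rank of $f_*E$ is less than $n!\,N$, and is therefore also $O(m^{n^2}+m^{3n})$, with an implied constant depending on $(X,H)$.
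\end{remark}

\end{document}
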